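\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\bb}{\mathbf b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\tM}{\widetilde M}
\newcommand{\tB}{\widetilde B}
\newcommand{\om}{o(\mu^\eta)}

\begin{document}

\title[Blow-up in free boundary incompressible elastodynamics]
{Finite-Time Blow-up for the Free Boundary Problem of Incompressible Neo-Hookean Elastodynamics}
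\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a periodic plate of incompressible neo-Hookean material with traction-free faces, in two and three dimensions. We construct smooth solutions, initially arbitrarily close to rest in $C^\infty$, for which the second fundamental form of the free surface and the velocity gradient blow up in finite time. No force is applied and the strain stays small. The singularity is a breaking Rayleigh wave, and it is asymptotically self-similar.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the lifespan of smooth motions of an incompressible neo-Hookean body with a free surface. In the region $\mathscr D_t\subset\R^n$, $n=2,3$, filled by the body, the velocity $v$, the deformation tensor $F$ and the pressure $p$ satisfy
\begin{subequations}\label{euler}
\begin{align}
&v_t+v\cdot\D v+\D p=\dv(FF^\top),\\
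&F_t+v\cdot\D F=\D v\,F,\\
&\dv v=0,\qquad \dv F^\top=0.
\end{align}
\end{subequations}
The boundary is carried by $v$ and bears no load. With $\mathbf n$ its unit normal,
\begin{equation}\label{traction}
(FF^\top-pI)\mathbf n=0\quad\text{on }\D\mathscr D_t.
\end{equation}
This condition conserves the energy $\frac12\int(|v|^2+|F|^2)$. We take $F$ to be the gradient of the motion, so that $\det F=1$. The body is a plate of unit thickness, $2\pi$-periodic along its faces, and its rest state is $(v,F,p)=(0,I,1)$.

Hao and Wang \cite{HW} extended the a priori estimates of Christodoulou and Lindblad \cite{CL} to \eqref{euler}, and bounded the second fundamental form $\theta$ of the boundary for a short time. They imposed $p=0$ and $F^\top\mathbf n=0$. This is the degenerate case of \eqref{traction} in which $\det F$ vanishes on the boundary, and it is now known to be locally well-posed under suitable stability conditions \cite{GW,LWZ}. For nondegenerate deformations the local theory goes back to Ebin and Simanca \cite{ES}; see Gu and Lei \cite{GL} for the problem with surface tension.

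It is natural to ask whether the solutions stay smooth. In the whole space, small localized solutions do, by theorems of Ebin \cite{Eb}, Sideris and Thomases \cite{ST}, Lei \cite{Lei} and X.~Wang \cite{Wa}. Small solutions are also global for some two-dimensional free boundary problems in which $F$ has one nonzero column, tangent to the boundary \cite{CaL,Cai}. For ideal fluids, a free surface can touch itself \cite{CCFGG,CS} and a cavity can collapse \cite{LY}.

A free elastic surface also carries Rayleigh waves. Their amplitude formally obeys a nonlocal equation of Burgers type \cite{La,Pa,Hu89,HIZ}, which is locally well-posed \cite{Hu06,BG}. Coulombel and Williams \cite{CW} justified this approximation for a compressible material, while the amplitude is smooth. Numerical solutions of the amplitude equations have long suggested that the waves break; see \cite{Pa,Hu11}. We know of no published proof that they do so in the equations of elasticity. We prove this for \eqref{euler}--\eqref{traction}.

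Let $\varrho=0.2955977\ldots$ be the root in $(0,1)$ of Rayleigh's equation $(1+\varrho^2)^2=4\varrho$. Write $u$ for the displacement, as a function of the material coordinates $x$ along the plate and $y\in[0,1]$ across it.

\begin{theorem}\label{main}
Let $n=2$ or $3$. There are $\beta\in(1,2)$, $C>1$ and a nonzero $m_*\in H^\infty(\R)$ with the following property. For every integer $k$ and every $\epsilon>0$ there are $T<\infty$ and a $C^\infty$ solution of \eqref{euler}--\eqref{traction} on $[0,T)$ such that:
\begin{enumerate}
\item[(i)] $\|u(0)\|_{C^k}+\|u_t(0)\|_{C^k}\le\epsilon$;
\item[(ii)] $|v|+|F-I|+|p-1|\le\epsilon$ for all $t<T$;
\item[(iii)] each of $\|\theta\|_{L^\infty(\D\mathscr D_t)}$, $\|\D v\|_{L^\infty(\mathscr D_t)}$ and $\|\D F\|_{L^\infty(\mathscr D_t)}$ lies between $C^{-1}(T-t)^{-1}$ and $C(T-t)^{-1}$;
\item[(iv)] for some curve $x_0(t)$ and some $\ell_0>0$, the local Rayleigh speed $c=(1-\varrho^2p^2)^{1/2}$ on the face $y=0$ satisfies
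\[
(T-t)\,c_x\big(t,\,x_0(t)+\ell_0(1-t/T)^\beta\xi\big)\to m_*(\xi)\quad\text{as }t\to T,
\]
locally uniformly in $\xi$.
\end{enumerate}
\end{theorem}

By (ii), the two faces remain disjoint graphs of small slope, and the strain stays far from Biot's threshold for surface instability \cite{Bi}. The singularity is therefore due neither to self-contact nor to ill-posedness. The data are selected from a finite-dimensional family. We make no claim about generic data or about continuation beyond $T$.

The proof has two parts. First we construct a smooth self-similar solution $m_*$ of the amplitude equation, by a fixed point argument for its Fourier transform in a set of probability measures. The argument resembles those used for coagulation equations \cite{EMR}; see also \cite{HQWW}. The inequality $\beta>1$ is essential. It makes the oscillation of the strain across the singular region tend to zero, so that the weakly nonlinear approximation improves as $t\to T$.

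Next we find an exact solution that follows $m_*$. Shear waves are controlled by repeated differentiation along the path of the Rayleigh wave, in the spirit of Kreiss's bounded derivative principle \cite{Kr}. From Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} we take the use of scaling to damp high derivatives, and the removal of finitely many unstable modes by a topological argument. Compare also \cite{OP} for perturbations of the Burgers equation.

Section \ref{sec.lag} contains the Lagrangian formulation, and Section \ref{sec.ray} the amplitude equation. The profile is constructed in Section \ref{sec.prof}. In Section \ref{sec.en} we prove the energy estimates under a priori assumptions, and in Section \ref{sec.just} we remove those assumptions. The local theory that we need is in the appendix.

\section{Reformulation in Lagrangian Coordinates}\label{sec.lag}

A two-dimensional solution gives a three-dimensional one in plane strain, so we take $n=2$. Let $\Omega=(\R/2\pi\mathbb Z)\times(0,1)$ and $F=I+\nb u$. The problem becomes
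\begin{equation}\label{lag}
u_{tt}=\dv(F-p\cof F),\qquad \det F=1,\qquad (F-p\cof F)e_2\big|_{\D\Omega}=0.
\end{equation}
From now on the velocity is $u_t$, and the letter $v$ is free. Put
\[
U=(F,p),\qquad \bb=(F,p,u_t),\qquad \bar\bb=(I,1,0).
\]
We always assume that $U$ is close to $(I,1)$. Constants written $C_0$ do not depend on the number of derivatives taken. A derivative is \emph{tangential} if it is a constant combination of $\D_t$ and $\D_x$.

The momentum equation reads $u_{tt}=\Delta u-\cof F\,\nb p$. Together with $\D_y\det F=0$, it can be solved for $u_{yy}$ and $p_y$. Thus, with smooth matrices $\cA_0,\cA_1$,
\begin{equation}\label{normal}
\D_y\bb=\cA_0(F)\D_t\bb+\cA_1(F)\D_x\bb.
\end{equation}

For pairs $V_i=(A_i,\pi_i)$ of a matrix and a scalar, define the symmetric forms
\begin{align*}
\cT(V_1,V_2,V_3)&=\pi_1\cof A_2:A_3+\pi_2\cof A_3:A_1+\pi_3\cof A_1:A_2,\\
\cH_U(V_1,V_2)&=A_1:A_2-\cT(U,V_1,V_2).
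\end{align*}
When they are applied to triples such as $\bb$, the third entry is ignored. The linearized problem for $V=(\nb v,\pi)$, with sources $g,f,G$, is
\begin{equation}\label{lin}
v_t=\omega+g,\qquad \int_\Omega\omega_t\cdot\phi+\cH_U(V,W)=\int_\Omega f\cdot\phi+G\cdot W,
\end{equation}
for all test pairs $W=(\nb\phi,\varpi)$, with no boundary condition on $\phi$. If $\D^a$ is a product of tangential derivatives, then $V=\D^aU$ solves \eqref{lin} with $f=g=0$ and
\[
G=G^a=\tfrac12\sum\cT(\D^{a_1}U,\D^{a_2}U,\cdot).
\]
The sum is over the splittings of $\D^a$ into two nonempty factors.

\begin{lemma}\label{l.energy}
For a solution of \eqref{lin} let $E=\int\frac12|\omega|^2+\frac12\cH_U(V,V)-G\cdot V$. Then
\begin{gather*}
\frac{dE}{dt}=\int-\tfrac12\cT(U_t,V,V)-G_t\cdot V+f\cdot\omega+O\big((|V|+|G|)|\nb g|\big),\\
\|\omega\|_{L^2}^2+\|\nb v\|_{L^2}^2\le C_0\big(E+\|G\|_{L^2}\|V\|_{L^2}+\|G\|_{L^2}^2\big).
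\end{gather*}
\end{lemma}

\begin{proof}
For the identity take $W=(\nb\omega,\pi_t)$. For the inequality, $\phi=0$ gives $|\cof F:\nb v|\le|G|$. Moreover $|\nb v|^2-2\det\nb v+(\dv v)^2=\frac12|\nb v+\nb v^\top|^2$. Korn's inequality holds on $\Omega$ with no lower-order term, because rotations are not periodic.
\end{proof}

Let $\Lambda=(1-\D_x^2)^{1/4}$ and $q>2$. We shall use
\begin{align}
\|\Lambda^{\pm1}(bh)\|_{L^2}&\lesssim\|b\|_{W^{1,q}}\|\Lambda^{\pm1}h\|_{L^2},\label{m1}\\
\|\Lambda^{-j}(bh)\|_{L^2}&\lesssim\|b\|_{L^q}\|\Lambda^{-j}h\|_{H^1},\qquad j=0,1,\label{m2}\\
\|[\Lambda,b]h\|_{L^2}&\lesssim\|b_x\|_{L^\infty_yL^2_x}\|h\|_{L^2}.\label{m3}
\end{align}
The first two follow from the trace and Sobolev inequalities. For the third, the kernel of the commutator in Fourier variables is at most $C|\widehat{b_x}(k-k')|(1+|k|+|k'|)^{-1/2}$. On dyadic blocks, put the factor of lowest frequency in $\ell^1$ and use the Cauchy--Schwarz inequality.

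\begin{lemma}\label{l.press}
Let $\|\bb-\bar\bb\|_{W^{1,q}}$ be small. For tangential $\D$ and $\D^a$,
\begin{align*}
\|\Lambda\D p\|_{L^2}&\lesssim\|\Lambda\nb\D u\|_{L^2}+\|\Lambda\D u_t\|_{L^2},\\
\|\D^ap\|_{L^2}&\le C_0\big(\|\nb\D^au\|_{L^2}+\|G^a\|_{L^2}\big)+C\sum\big\||\nb\D^{a_1}u|\,|\D^{a_2}u|\big\|_{L^{\tilde q}}.
\end{align*}
The sum is over the splittings of $\D_t^2\D^a$ with $1\le|a_1|\le|a_2|$. Any $\tilde q\in(1,2]$ may be used in each term.
\end{lemma}

\begin{proof}
Let $A=\cof F$. Given $h$, solve $\dv(A^\top A\nb\psi)=h$ with $\psi|_{\D\Omega}=0$, and put $\phi=A\nb\psi$. Then $A:\nb\phi=h$. By \eqref{m1}, \eqref{m2} and perturbation from the Laplacian,
\[
\|\Lambda^{-j}\psi\|_{H^2}+\|\Lambda^{-j}\phi\|_{H^1}\le C_0\|\Lambda^{-j}h\|_{L^2},\qquad j=0,1.
\]
Test \eqref{lin} with $(\nb\phi,0)$. This bounds $\int h\,\D^ap$, apart from the term
\[
\int\D_t^2\D^au\cdot\phi=-\int\psi\,A:\nb\D_t^2\D^au.
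\]
Since $\D_t^2\D^a\det F=0$, this term is a combination of the integrals
\[
\int\psi\cof\nb\D^{a_1}u:\nb\D^{a_2}u=-\int\D^{a_2}u\cdot(\cof\nb\D^{a_1}u)\nb\psi.
\]
The second estimate follows by duality, since $\nb\psi\in H^1$. For the first, the only products are $\D u_t\,\nb u_t$ and $u_{tt}\,\nb\D u$. Here $\nb u_t$ and $u_{tt}$ are small in $L^q$, and we use \eqref{m2} with $j=1$.
\end{proof}

\section{Rayleigh Waves and the Amplitude Equation}\label{sec.ray}

At a boundary point, \eqref{lag} forces $U$ to be a \emph{traction-free state}
\[
U_\circ=(F_\circ,p_\circ)=\big(O\operatorname{diag}(\lambda,\lambda^{-1}),\lambda^{-2}\big),\qquad O\in SO(2).
\]
Put $c_\circ=(1-\varrho^2p_\circ^2)^{1/2}$. On the half-plane of points $X=(\xi,Y)$ with $Y>0$, linear waves travelling at speed $c_\circ$ are governed by the form
\[
\cJ(V,W)=\cH_{U_\circ}(V,W)-c_\circ^2\,\D_\xi v\cdot\D_\xi\phi.
\]
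Rotate $v$ by $O^{-1}$, use the variables $(\lambda\xi,Y/\lambda)$, and replace $\pi$ by $\lambda^2\pi$. Up to a constant factor, this turns $\cJ$ and $\cT$ into the forms of the rest state. At rest, $\int\cJ(V,\cdot)=0$ means
\[
\varrho^2v_{\xi\xi}+v_{YY}=\nb\pi,\quad\dv v=0;\qquad \D_Yv_1+\D_\xi v_2=2\D_Yv_2-\pi=0\ \text{ on }Y=0.
\]
For each $k\ne0$, the decaying solutions of frequency $k$ are the multiples of
\begin{equation}\label{mode}
v=\frac{e^{ik\xi}}{|k|}\big(i\operatorname{sgn}k\;\zeta'(|k|Y),\ \zeta(|k|Y)\big),\qquad \pi=(1-\varrho^2)e^{ik\xi-|k|Y},
\end{equation}
where $\zeta(Y)=\varrho^{-1/2}e^{-\varrho Y}-e^{-Y}$.

We write $a(\xi)=\int\hat a(k)e^{ik\xi}dk$. Let $\cR[a]=(\nb v[a],\pi[a],-c_\circ\D_\xi v[a])$ be the superposition of these modes for which
\[
-\varrho^2p_\circ c_\circ^{-1}\,\pi[a]\big|_{Y=0}=a.
\]
Thus the amplitude $a$ is the first variation of the Rayleigh speed along the boundary. Let $\mathscr S_0$ be the space of real functions with Fourier transform in $C_c^\infty(\R\setminus\{0\})$.

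\begin{lemma}\label{l.fred}
If $V\in L^2$ and $\int\cJ(V,W)=\int G\cdot W$ for all $W$, then $V$ is within $C\|G\|_{L^2}$ of a Rayleigh wave $\cR[a]$ in $L^2$.

Conversely, let $f,G$ be Schwartz functions with $\xi$-spectrum in $|k|\ge1/R$. If $W\mapsto\int f\cdot\phi+G\cdot W$ vanishes on Rayleigh waves, then it equals $\int\cJ(V,W)$ for a Schwartz pair $V$. One can take $V$ linear in $(f,G)$ and smooth in $U_\circ$, with bounds polynomial in $R$.
\end{lemma}

\begin{proof}
Take the Fourier transform in $\xi$ and rescale to $k=\pm1$. We obtain a self-adjoint boundary value problem for an ordinary differential system with constant coefficients and characteristic roots $\pm1,\pm\varrho$. No root is imaginary, so the problem is Fredholm on $H^1\times L^2$. Its kernel is spanned by \eqref{mode}. Its inverse on the orthogonal complement is given by variation of constants, with exponentially decaying kernels. Both statements follow.
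\end{proof}

For $0\le z\le\frac14$ define
\[
\Theta(z)=(1-\varrho)^2+\frac{\sqrt\varrho\,(3+\varrho)}{1+bz}-\frac{1+3\varrho}{1+bz/\varrho},\qquad b=\frac{(1-\varrho)^2}{2(1+\varrho)},\qquad\vartheta(z)=\frac{\Theta(z)}{\Theta(0)}.
\]
For frequencies with $k_1+k_2+k_3=0$, let $k_{\max}=\max|k_i|$, and evaluate $\vartheta$ at $z=|k_1k_2k_3|/k_{\max}^3$.

\begin{lemma}\label{l.kernel}
There is $\Gamma=\Gamma(U_\circ)>0$ such that
\begin{align}
\int\D_\xi v[a_1]\cdot\D_\xi v[a_2]\,dX&=\Gamma\int\hat a_1(k)\hat a_2(-k)\frac{dk}{|k|},\label{quad}\\
\int\cT(\cR[a_1],\cR[a_2],\cR[a_3])\,dX&=-2c_\circ\Gamma\iint_{k_1+k_2+k_3=0}\frac{\vartheta}{k_{\max}}\,\hat a_1(k_1)\hat a_2(k_2)\hat a_3(k_3).\label{cubic}
\end{align}
\end{lemma}

\begin{proof}
The first formula follows by scaling. Let $P_k=e^{-|k|Y}$ and $S_k=e^{-\varrho|k|Y}$, and recall that $1+\varrho^2=2\sqrt\varrho$. For two modes \eqref{mode}, the product $\cof\nb v_k:\nb v_l$ equals $e^{i(k+l)\xi}$ times
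\begin{align*}
&-(2-2\sqrt\varrho)(P_kS_l+S_kP_l)&&\text{if }kl>0,\\
&-4P_kP_l+(2+2\sqrt\varrho)(P_kS_l+S_kP_l)-4\varrho S_kS_l&&\text{if }kl<0.
\end{align*}
Take the frequencies $k,l,-1$ with $k,l>0$ and $k+l=1$. Then $\int_0^\infty\cT\,dY$ is $4(1-\varrho^2)$ times
\[
\frac{\sqrt\varrho-\varrho}{1+\varrho}+\frac{\sqrt\varrho}{1+k+\varrho l}+\frac{\sqrt\varrho}{1+l+\varrho k}-\frac{\varrho}{\varrho+k+\varrho l}-\frac{\varrho}{\varrho+l+\varrho k}=\frac{\Theta(kl)}{2(1+\varrho)}.
\]
This proves \eqref{cubic} up to a constant factor.

To find the factor, differentiate the identity $\int\cJ(\cR[a_2],\cR[a_3])=0$ along a curve of traction-free states. We get
\begin{equation}\label{HF}
\int\cT(\dot U_\circ,\cR[a_2],\cR[a_3])=-2c_\circ\dot c_\circ\int\D_\xi v[a_2]\cdot\D_\xi v[a_3].
\end{equation}
As $k_1\to0$ the first mode tends to a constant tangent vector $\dot U_\circ$ with $\dot c_\circ=1$. Since $\vartheta(0)=1$, the factor is as stated.
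\end{proof}

For $m\in H^2(\R)$ put $a=\int_0^\xi m$. Let $\mathcal B[m]$ be $\cR[a]$ minus its value at $X=0$. Its gradient is given by bounded multipliers applied to $m$, so it is well defined and $O(|X|\,\|m\|_{H^1})$. Let $\cN$ be the bilinear Fourier multiplier with symbol
\[
\frac1{2k_1k_2}\Big(k_1^2+k_2^2-\frac{|k_1+k_2|^3\,\vartheta}{k_{\max}}\Big).
\]
This symbol is bounded and homogeneous of degree zero. The amplitude equation is
\[
m_t=Q(m):=\cN(m,m)-a\,m_\xi.
\]
It arises as follows. By \eqref{quad}, each $\psi\in\mathscr S_0$ determines a Schwartz Rayleigh wave $W^\psi=(\nb\phi^\psi,\varpi^\psi)$ for which the first of the identities
\begin{equation}\label{key}
-2c_\circ\int\D_\xi v[m]\cdot\phi^\psi=\int_\R m\psi,\qquad \int\cT(\mathcal B[m],\cR[m],W^\psi)=\int_\R Q(m)\psi
\end{equation}
holds for all $m$. The second then follows from \eqref{cubic} and \eqref{HF} for $m\in\mathscr S_0$, and by density for $m\in H^2$.

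\section{The Self-Similar Profile}\label{sec.prof}

\begin{theorem}\label{t.prof}
There are $\beta\in(1,2)$ and a nonzero $m_*\in H^\infty(\R)$ with
\begin{equation}\label{profile}
m_*+\beta\xi m_*'=Q(m_*),\qquad\|\hat m_*\|_{L^1}\le\tfrac45.
\end{equation}
For every $\sigma<1/\beta$ and all $j,J$,
\begin{equation}\label{symbol}
|(k\D_k)^j\hat m_*(k)|\lesssim|k|^{\sigma-1}(1+|k|)^{-J}.
\end{equation}
\end{theorem}

We look for $m_*$ as a multiple of $-\int\cos k\xi\,d\nu(k)$, where $\nu$ is a probability measure on $(0,\infty)$. In this section $n\ge l$ are the larger and the smaller of two independent samples of $\nu$, $x=l/n$, and $\mathbf E$ is expectation. A subscript $\pm$ means evaluation at
\[
z_+=\frac{x}{(1+x)^2},\qquad z_-=x(1-x).
\]
Put
\[
\cC(G)=\mathbf E\,\frac{(1+x)^2\vartheta_+G(n+l)-(1-x)^3\vartheta_-G(n-l)}{4x}.
\]
For $m_*=-\alpha^{-1}\int\cos k\xi\,d\nu$ and $\beta=\gamma/\alpha$, the Fourier transform of the equation in \eqref{profile}, tested against $G$, is
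\begin{equation}\label{weak}
\int(\alpha G+\gamma kG')\,d\nu=\cC(G).
\end{equation}
Let $\nu_j=\int k^jd\nu$, and write $\cC_j=\cC(k^j)=\frac14\mathbf E[n^jK_j(x)]$. The functions $K_j$ are smooth for integers $j\ge0$, and $K_j(0)=2j+5$.

\begin{lemma}\label{l.num}
For $0<x\le1$,
\[
0\le\vartheta_+-(1-x)\vartheta_-\le4x,\qquad 5\le K_0\le6,\qquad 9<\frac{K_2}{1+x^2}\le12.4.
\]
\end{lemma}

\begin{proof}
We have $\vartheta=1+zh(z)$, where, with coefficients correct to the digits shown,
\[
h(z)=\frac{3.04675}{1+0.64780z}-\frac{0.85526}{1+0.19149z}.
\]
So $h$ is decreasing and convex on $[0,\frac14]$, and
\[
h(0)<2.2,\qquad h(\tfrac3{16})<1.893,\qquad h(\tfrac29)<1.844,\qquad h(\tfrac14)>1.8.
\]
With $w=(1-x)^2$ we have
\begin{gather*}
\vartheta_+-(1-x)\vartheta_-=x\big(1+(1+x)^{-2}h_+-wh_-\big),\\
K_0=4+w+h_+-w^2h_-,\qquad K_2=8(1+x^2)+w^2+(1+x)^2h_+-w^3h_-.
\end{gather*}
The first claim follows from $(1+x)^{-2}\ge w$. The upper bound on $K_2$ follows from $(1+x)^2=2(1+x^2)-w$ and $h_+\le2.2$.

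If $x\le\frac12$, then $z_+\le z_-$, and so $h_+\ge h_-\ge1$. This gives $K_0\ge5+w-w^2$ and $K_2\ge8(1+x^2)+(1+x)^2$. If $x\ge\frac12$, then $w\le\frac14$, and both lower bounds follow from $1.8\le h\le2.2$.

It remains to show that $w+h_+-1.8w^2\le2$. The function $z_+=\frac14\big(1-w(2-\sqrt w)^{-2}\big)$ is concave and decreasing in $w$, so $h_+$ is convex and increasing in $w$. At $w=\frac14,\frac49,1$ we have $z_+=\frac29,\frac3{16},0$. Hence $h_+\le c_1+c_2w$, where $(c_1,c_2)$ is
\[
(1.844,\,0)\text{ on }[0,\tfrac14],\qquad(1.782,\,0.25)\text{ on }[\tfrac14,\tfrac49],\qquad(1.66,\,0.54)\text{ on }[\tfrac49,1].
\]
In each case $c_1+(1+c_2)^2/7.2<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.prof}]
\emph{Step 1: The map.} Given $\nu$ with $\nu_2=1$, set $\alpha=\cC_0$ and $\gamma=(\cC_2-\alpha)/2$. Since $\mathbf E[n^2(1+x^2)]=2$, Lemma \ref{l.num} gives
\begin{equation}\label{ag}
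\tfrac54\le\alpha\le\tfrac32,\qquad4.5<\alpha+2\gamma\le6.2,\qquad\tfrac32<\gamma<\tfrac52,\qquad1<\gamma/\alpha\le1.98.
\end{equation}
Let $\nu^\sharp$ be the measure whose density at $K>0$ is
\begin{equation}\label{density}
\frac K\gamma\Big[(2\gamma-\alpha)\int_{k>K}\frac{d\nu}{k^2}+\mathbf E\,\frac{\vartheta_+1_{K<n+l}-(1-x)\vartheta_-1_{K<n-l}}{4nl}\Big].
\end{equation}
It is nonnegative by Lemma \ref{l.num}, and
\[
\gamma\int(2G+kG')\,d\nu^\sharp=(2\gamma-\alpha)\int G\,d\nu+\cC(G).
\]
So a fixed point solves \eqref{weak}. Taking $G=k^j$ gives
\begin{equation}\label{moments}
(j+2)\gamma\,\nu^\sharp_j=(2\gamma-\alpha)\nu_j+\cC_j,
\end{equation}
and in particular $\nu_0^\sharp=\nu_2^\sharp=1$.

\emph{Step 2: High frequencies.} For integers $j\ge3$ we have $K_j\le2j+5+C_jx$. Hence $\cC_j\le(j+\frac52)\nu_j+C_j\nu_{j-1}$. Also $\alpha+j\gamma\ge j+3$ by \eqref{ag}. Therefore
\[
\nu_j^\sharp\le\Big(1-\frac1{5(j+2)}\Big)\nu_j+C_j\nu_{j-1}.
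\]
We can thus choose $L_3,L_4,\ldots\ge1$ in turn so that the bounds $\nu_j\le L_j$ are preserved. They imply $\nu(k\ge\frac12)\ge c_1:=9/(16L_4)$.

\emph{Step 3: Low frequencies.} If $G$ is nonincreasing, then
\begin{equation}\label{mono}
\cC(G)\le\tfrac14\mathbf E[K_0(x)G(n)].
\end{equation}
Take $G=k^{-\sigma}$ with $0<\sigma<1$. Order three independent samples as $k_1\le k_2\le k_3$, and write $G_i=G(k_i)$ and $K^{ij}=K_0(k_i/k_j)$. Symmetrizing over the three samples gives
\begin{align*}
\alpha\nu_{-\sigma}-\cC_{-\sigma}&\ge\tfrac1{12}\mathbf E\big[K^{23}(G_1-G_3)+(K^{13}-K^{12})(G_2-G_3)\big]\\
&\ge\tfrac13\mathbf E[G_1-G_3]\ge\tfrac13c_1(\nu_{-\sigma}-2).
\end{align*}
By \eqref{moments}, the bound $\nu_{-\sigma_0}\le4$ is preserved for $\sigma_0=c_1/15$.

The probability measures with $\nu_2=1$, $\nu_j\le L_j$ and $\nu_{-\sigma_0}\le4$ form a convex set that contains $\delta_1$. The moment bounds make this set weakly compact and the map $\nu\mapsto\nu^\sharp$ continuous on it. The Schauder--Tychonoff theorem gives a fixed point $\nu$. By \eqref{ag}, $\beta=\gamma/\alpha\in(1,2)$ and $\|\hat m_*\|_{L^1}=1/\alpha\le\frac45$.

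\emph{Step 4: Decay and regularity.} Use \eqref{weak} and \eqref{mono} with $G=(k+\epsilon)^{-\sigma}$, and let $\epsilon\to0$. We get $(\alpha-\sigma\gamma)\nu_{-\sigma}\le\frac32\nu_{-\sigma/2}^2$. By repeated doubling, $\nu_{-\sigma}<\infty$ for all $\sigma<1/\beta$. Minkowski's inequality in \eqref{density} now gives
\begin{equation}\label{L2}
\big\||k|^{j}\hat m_*\big\|_{L^2}\lesssim\nu_{j-1/2}+\mathbf E[n^jl^{-1/2}]<\infty\qquad\text{for real }j>\tfrac12-\tfrac1\beta.
\end{equation}
Since $\beta<2$, this shows that $m_*\in H^\infty$. The space $\mathscr S_0$ is dense among Schwartz functions for the norm $\|\psi\|_{L^2}+\|\langle\xi\rangle\psi'\|_{L^2}$. Hence \eqref{weak} implies \eqref{profile}.

Write the equation as
\[
\Big(\beta+\int_0^1m_*(t\xi)\,dt\Big)\,\xi m_*'=\cN(m_*,m_*)-m_*.
\]
The first factor is at least $\frac15$, and $\xi\D_\xi$ obeys the Leibniz rule on $\cN$. By induction, $(\xi\D_\xi)^jm_*\in H^\infty$ for all $j$. Interpolating with \eqref{L2} on dyadic intervals of $k$ gives \eqref{symbol}.
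\end{proof}

Let $a_*=\int_0^\xi m_*$. In self-similar variables, the linearization of the amplitude equation about $m_*$ is
\[
\cL w=-w-(\beta\xi+a_*)w'+\mathcal Kw,\qquad\mathcal Kw=2\cN(m_*,w)-m_*'\int_0^\xi w.
\]

\begin{lemma}\label{l.dich}
Let $N$ be a large integer and $\mathbb H=H^{N-1/2}(\R)$. There are arbitrarily small $\eta>0$ for which the following holds. There are a space $\mathbb E\subset\mathscr S_0$ of finite dimension $d$ and functions $\psi_1,\dots,\psi_d\in\mathscr S_0$ such that $\Pi w=(\int w\psi_i)_i$ is invertible on $\mathbb E$.

Moreover, let $w$ solve $w_s=(\cL+\eta(\beta-1))w$ on a closed interval, possibly unbounded, and be bounded in $\mathbb H$. Suppose that $w\in\mathbb E$ at the left endpoint, if there is one, and that $\Pi w=0$ at the right endpoint, if there is one. Then $w=0$.
\end{lemma}

\begin{proof}
Let $r=N-\frac12$. The transport part of $\cL$ generates a group on $\mathbb H$. By Young's inequality and \eqref{symbol}, $\mathcal K$ is bounded on $\mathbb H$, and $\|\mathcal Kw\|_{\dot H^r}\le C_0\|w\|_{\dot H^r}+C\|w\|_{H^{r-1}}$. It is compact from $\mathbb H$ to $L^2$; for the first term, the kernel in Fourier variables is Hilbert--Schmidt. Integration by parts and the expansion of the commutator $[|\D|^r,a_*]$ give
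\begin{align*}
\langle\cL w,w\rangle_{L^2}&=-(1-\tfrac\beta2)\|w\|_{L^2}^2+\langle(\mathcal K+\tfrac12m_*)w,w\rangle_{L^2},\\
\langle\cL w,w\rangle_{\dot H^r}&\le\big(C_0-(r-\tfrac12)(\beta-\tfrac45)\big)\|w\|_{\dot H^r}^2+C\|w\|_{H^{r-1}}\|w\|_{H^r}.
\end{align*}
Take $N$ large and add a small multiple of the second line to the first. This shows that $\cL$ is a compact perturbation of the generator of an exponentially decaying semigroup.

Such an operator generates a quasi-compact semigroup \cite[Section V.3]{EN}. That is, $\mathbb H$ is the sum of an invariant subspace on which the semigroup decays exponentially and a finite-dimensional one on which all eigenvalues have nonnegative real part. For small $\eta>0$, the semigroup of $\cL+\eta(\beta-1)$ still decays exponentially on the first space $\mathbb H_s$, and it grows exponentially on the second space $\mathbb H_u$.

Let $d=\dim\mathbb H_u$. By density, choose $\Pi$ invertible on $\mathbb H_u$, and then $\mathbb E$ very close to $\mathbb H_u$. The condition on the left, or boundedness as $s\to-\infty$, keeps $w$ in a narrow cone about $\mathbb H_u$. On this cone $\Pi$ vanishes only at $0$. The condition on the right, or boundedness as $s\to\infty$, then forces the component in $\mathbb H_u$ to vanish. Hence $w=0$.
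\end{proof}

\section{The Energy Estimates}\label{sec.en}

\subsection*{Scales and a priori assumptions}
Fix $\sigma\in(\frac12,\frac1\beta)$. The other parameters are chosen in this order: $N\ge10$ large, $\kappa>0$ small, $\eta>0$ small, $q>2$ close to $2$, $L$ large, and finally $\ell_0>0$ small. Put
\begin{gather*}
T=\ell_0^{-L},\qquad\tau=T-t=Te^{-s},\qquad\ell=\ell_0e^{-\beta s},\\
\eps=\ell/\tau,\qquad\mu=\ell_0e^{-(\beta-1)s},\qquad R=\mu^{-\kappa}.
\end{gather*}
Since $\beta>1$, we have $\mu^{\beta/(\beta-1)}\le\ell\le\mu$ and $\mu^{L+1}\le\eps\le\mu$.

Given a solution of \eqref{lag}, let $x_0(0)=0$ and $\dot x_0=c_\circ$. Here the subscript $\circ$ means evaluation at $(t,x_0(t),0)$, and Section \ref{sec.ray} is applied with this state. We use the variables $X=(x-x_0,y)/\ell$ and write $\|\cdot\|$ for the norm of $L^2(dX)$. Now $\nb=\nb_X$, and
\[
\D_0=\ell\D_t,\qquad D_c=\D_0+c\,\D_\xi,\qquad\Lambda=(\ell^2-\D_\xi^2)^{1/4}.
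\]
Time derivatives act on the unscaled functions. The factors $\ell$, $\tau$ and the speed $c$ are inserted afterwards. Define
\[
B=\eps^{-1}(\bb-\bb_\circ),\qquad M=\tau\bb_x=\D_\xi B,\qquad Z_c=\tau(\bb_t+c\,\bb_x).
\]
Write $D_\circ,Z_\circ$ when $c=c_\circ$. Then $D_cM=\D_\xi Z_c$ and $d\bb_\circ/ds=Z_\circ|_{X=0}$.

Let $P_R$ be a smooth even multiplier in $\xi$ that removes the frequencies $|k|\le1/R$ and keeps $|k|\ge2/R$. Put
\[
m_R=P_Rm_*,\quad M_R=\cR[m_R],\quad B_R=\mathcal B[m_R],\quad\tM=M-M_R,\quad\tB=B-B_R.
\]
By \eqref{symbol}, for every $j$,
\begin{equation}\label{MR}
\begin{gathered}
|\nb^jM_R|\lesssim\langle X\rangle^{-\sigma-j},\qquad|B_R|\lesssim\langle X\rangle^{1-\sigma},\\
\|m_R-m_*\|_{H^j}+\|\xi(m_R-m_*)'\|_{H^j}+\|\D_sm_R\|_{H^j}\lesssim R^{1/2-\sigma}.
\end{gathered}
\end{equation}
Call a function \emph{localized} if it and its derivatives of order up to $N+3$ are $O(R^C\langle X/R^C\rangle^{-J})$ for every $J$, with $C$ fixed. Examples are $M_R$, $v[m_R]$, and $B_R$ minus a constant. We choose $\kappa$ so that all the powers $R^C$ that occur are at most $\mu^{-1/4}$. A localized function is regarded as a function on $\Omega$ by cutting it off at $|X|\sim1/(10\ell)$. This causes errors smaller than every power of $\mu$, which we omit. We take $\eta<\min\{\kappa(\sigma-\frac12),\,1-\frac\beta2,\,\frac18\}$ as in Lemma \ref{l.dich}.

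Our norms are
\[
\|h\|_\cX=\|\Lambda h\|+\|\D_\xi^Nh\|,\qquad[h]=\|\Lambda h\|+\sum_{1\le i+j\le N}\|\D_0^i\D_\xi^jh\|.
\]
For a triple $(\nb v,\pi,\omega)$ and $\psi\in\mathscr S_0$, let $I_\psi=\int(\omega-c_\circ\D_\xi v)\cdot\phi^\psi\,dX$. By \eqref{key}, $I_\psi(\cR[m])=\int m\psi$.

In this section we assume that, for $0\le s\le S$,
\begin{equation}\label{A1}
\|\tM\|_\cX+[Z_\circ]\le\mu^\eta,\qquad\|\bb-\bar\bb\|_{W^{1,q}(\Omega)}\le\delta:=\ell_0^{\eta/2}.
\end{equation}
We assume that at $s=0$, for some $e\in\mathbb E$ with $\|e\|_{\mathbb H}\le1$,
\begin{equation}\label{A2}
\|\tM-\ell_0^\eta\cR[e]\|_\cX+[Z_\circ]+\|\bb-\bar\bb\|_{W^{1,q}(\Omega)}\le\ell_0.
\end{equation}
Finally, we assume that at $s=S$,
\begin{equation}\label{A3}
I_{\psi_i}(\tM)=0,\qquad i=1,\dots,d.
\end{equation}
Norms marked with $\Omega$ are unscaled. The symbol $o(\cdot)$ refers to $\ell_0\to0$, uniformly in $s$, $S$ and the solution.

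\begin{theorem}\label{t.en}
Under \eqref{A1}--\eqref{A3}, for $0\le s\le S$,
\[
\|\tM\|_\cX+[Z_\circ]=\om,\qquad\|\bb-\bar\bb\|_{W^{1,q}(\Omega)}=o(\delta),\qquad e=o(1).
\]
\end{theorem}

We begin with two consequences of \eqref{A1}. Here $\D^a$ denotes rescaled tangential derivatives.

\begin{lemma}\label{l.inf}
Let $h$ be $\D_\xi^j\tM$ or $\D^aZ_\circ$, with $j,|a|\le N-2$. Then $\|h\|_{L^\infty}+\|\D_Yh\|\lesssim\mu^\eta$. Moreover,
\begin{gather*}
\|\nb\tB\|_{L^\infty}+\|\tM\|_{L^\infty_YL^2_\xi}\lesssim\mu^\eta,\qquad\|(U-U_\circ)\otimes M\|_\cX=\om,\\
\|\bb-\bar\bb\|_{W^{1,q}(\Omega)}=o(\delta).
\end{gather*}
\end{lemma}

\begin{proof}
Apply the one-dimensional Agmon inequality in $Y$ to each Fourier mode, and sum over the modes. For $j\ge2$ and any fixed $\epsilon\in(0,1]$ this gives
\begin{equation}\label{agmon}
\|h\|_{L^\infty}^2\lesssim\big(\epsilon\|\Lambda h\|+C_\epsilon\|\D_\xi^jh\|\big)\big(\|\D_Yh\|+\ell\|h\|\big).
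\end{equation}
With $\cA=\cA_1-c_\circ\cA_0$, equation \eqref{normal} reads $\D_YB=\cA(F)M+\cA_0(F)Z_\circ$. Apply $\D_\xi$ and $D_\circ$ to obtain $\D_YM$ and $\D_YZ_\circ$. By \eqref{m2}, the terms in which $F$ is differentiated are at most $C\delta\|(M,Z_\circ)\|_{H^1(\Omega)}$, and they can be absorbed. So $\|\D_Y(M,Z_\circ)\|\lesssim1$. Then \eqref{agmon} shows that $M$ and $Z_\circ$ are bounded, and $|U-U_\circ|\lesssim\eps|X|$.

Rayleigh waves satisfy $\D_YB_R=\cA(F_\circ)M_R$. Hence
\begin{equation}\label{DY}
\D_Y\tB=\cA(F)\tM+\cA_0(F)Z_\circ+\big(\cA(F)-\cA(F_\circ)\big)M_R,
\end{equation}
and the last term is $O(\eps R^C)$. The same argument now bounds $\tM$, $Z_\circ$ and $\nb\tB$ by $C\mu^\eta$. Further tangential derivatives of the coefficients carry a factor $\eps$. The first claim follows by induction on the order.

By \eqref{DY} and \eqref{m1}, $\|\Lambda\D_Y\tB\|\lesssim\mu^\eta$. Since $\tM=\D_\xi\tB$, the trace inequality gives the bound in $L^\infty_YL^2_\xi$. In $\cX$, the product of $U-U_\circ$ with $M_R$ is $O(\eps R^C)$, and its product with $\tM$ is $O(\delta\mu^\eta+\eps)$.

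Finally, $\nb Z_\circ=O(\mu^\eta)$ in $L^2\cap L^\infty$. So $\|Z_\circ\|_{W^{1,q}(\Omega)}\lesssim\ell^{2/q-1}\mu^\eta\le\mu^{3\eta/4}$ if $q$ is close to $2$. As $Z_\circ$ is the $s$-derivative of $\bb(t,x_0(t)+\cdot,\cdot)$, integration gives the last claim.
\end{proof}

\begin{lemma}\label{l.loc}
Let $h$ be $\tM$, or $Z_c$ with $c-c_\circ=O(\mu^\eta)$. Let $A$ be a component of $\tau U_t$ or of $M_R$. For every $\epsilon>0$,
\[
\|\Lambda(Ah)\|+\|A\Lambda h\|+\|[\Lambda,B]\D_0h\|\le(\epsilon+o(1))\mu^\eta+C_\epsilon\sup_{|X|\le C_\epsilon}\big(|h|+|\D_0h|\big).
\]
\end{lemma}

\begin{proof}
We use \eqref{m3}, which is invariant under our rescaling, and the inequality $\|\Lambda(Ah)\|\lesssim\|A\|_{L^\infty}\|\Lambda h\|+\|\Lambda A\|\|h\|_{L^\infty}$. By Lemma \ref{l.inf}, we may replace $\tau U_t$ by $-c_\circ M_R$ and $B$ by $B_R$, at a cost $O(\mu^{2\eta})$. We may then replace $R$ by a large fixed number $R_1$, at a cost $O(R_1^{1/2-\sigma}\mu^\eta)$.

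The coefficients are now Schwartz functions, up to a constant in the commutator. The functions $h$ and $\D_0h$, with two $\xi$-derivatives, are $O(\mu^\eta)$ in $L^\infty$. The kernel of $\Lambda$ is integrable at infinity. The claim follows by interpolation on a large ball.
\end{proof}

We next rescale Lemma \ref{l.energy}. Suppose $V$ is of the size of $j$ derivatives of $M$, where $\Lambda$ counts as $j=\frac12$. The rescaled energy is $(\tau\ell^{j-1})^2$ times the original one. Therefore
\begin{multline}\label{E}
\frac{dE}{ds}+2\big(1+(j-1)\beta\big)E=-\int\tfrac12\cT(\tau U_t,V,V)+\eps^{-1}\D_0G\cdot V\\
+O\big(\eps^{-1}(\|f\|+\|\nb g\|)\,\|(V,\omega,G)\|\big).
\end{multline}
The damping coefficient is at least $2-\beta$, which exceeds the decay rate of $\mu^{2\eta}$.

We say that a quantity is $\om$ \emph{in mean} if its $L^2(ds)$ norm is $\om$ on every subinterval of $[0,S]$ of length at most one. By Gronwall's inequality, $E\le o(\mu^{2\eta})$ whenever this holds at $s=0$ and the right side of \eqref{E} is $\mu^\eta$ times such a quantity.

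\begin{proof}[Proof of Theorem \ref{t.en}]
Fix the constant speed $c=c_\circ|_{s=S}$, and write $D=D_c$ and $Z=Z_c$. By Lemma \ref{l.inf}, $|c-c_\circ|\lesssim\mu^\eta$. Since $Z=Z_\circ+(c-c_\circ)M$, the bounds for $Z_\circ$ hold for $Z$ as well.

\smallskip
\emph{Step 1: The energies of $Z$.} For $1\le|a|\le N$, $\D^aZ$ solves \eqref{lin} with $f=g=0$. Its source $G$ is a sum of products $\eps\,\D^{a'}\mathsf M\,\D^{a''}Z$, where $\mathsf M\in\{M,Z\}$ and $|a'|+|a''|=|a|-1$. These are $O(\eps)$ in $L^2$ if $|a|>1$. They are $O(\delta\mu^\eta)$ if $|a|=1$, by \eqref{A1}, because $\cT$ never multiplies two pressures. The source for $\Lambda Z$ is a commutator $[\Lambda,U]Z$, which is $O(\delta\mu^\eta)$ by \eqref{m1}.

After rescaling, each term of the sum in Lemma \ref{l.press} has the form
\[
\eps\,\ell^{2/\tilde q-2}\,\|\D^{a'}\mathsf M\,\D^{a''}\mathsf M\|_{L^{\tilde q}},\qquad|a'|+|a''|=|a|.
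\]
If both factors are differentiated, or one is localized, this is $\om$ for $\tilde q$ close to $1$. Otherwise, the differentiated factor is a localized function plus $O(\mu^\eta)$ in $L^2$. For the second part, the choice $1/\tilde q=1/2+1/q$ gives $O(\delta\mu^\eta)$. Lemmas \ref{l.energy} and \ref{l.press} now give
\begin{equation}\label{equiv}
\|\D^aZ\|^2\le C_0E+o(\mu^{2\eta})
\end{equation}
for the corresponding energy $E$, and likewise for $\Lambda Z$.

\smallskip
\emph{Step 2: Derivatives along the wave.} For $V=D^NZ$, every factor in $G$ is a derivative of $Z$. So $\eps^{-1}\|\D_0G\|\lesssim\mu^{2\eta}$. Also $\|\tau U_t\|_{L^\infty}\le C_0$. By \eqref{E} and \eqref{equiv},
\[
\frac{dE}{ds}\le-(2N-C_0)E+o(\mu^{2\eta}).
\]
At $s=0$ we have $D^NZ=(c-c_\circ)^{N+1}\D_\xi^NM+O(\ell_0)$. Hence $\|D^NZ\|=\om$ if $N$ is large.

Let $z_i=\|D^i\D_\xi^{N-i}Z\|$. We use the identity
\[
\|Dh\|^2=-\langle h,D^2h\rangle+\eps\frac d{ds}\langle h,Dh\rangle+O(\eps\|h\|\,\|Dh\|).
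\]
Take $h=D^{i-1}\D_\xi^{N-i}Z$ with $1\le i<N$, and move one $\D_\xi$ in the first inner product. On intervals of length at most one, $\int z_i^2\,ds\le\int z_{i-1}z_{i+1}\,ds+O(\eps)$. By downward induction, $z_i=\om$ in mean for $i\ge1$.

Now take $h=\D_\xi^{N-1}\tM$. The first two time derivatives of $M_R$ in the frame of $x_0$ are $O(\eps R^C)$. So in $L^2$,
\[
Dh=\D_\xi^NZ_\circ+\om,\qquad D^2h-\D_\xi^NDZ=\om.
\]
The same identity shows that $\|\D_\xi^NZ_\circ\|=\om$ in mean. By \eqref{agmon}, so is $\|Z_\circ\|_{L^\infty}$. Integrating $dc_\circ/ds$ from $s$ to $S$, we get $c-c_\circ=\om$.

Thus $z_0=\om$ in mean too. By \eqref{agmon}, the same holds for the $L^\infty$ norms of $Z$ and $\D_0Z$. It also holds for the $L^2$ norm of $\D^aZ$ on any fixed ball, for $1\le|a|\le N$. Indeed, the $z_i$ control the frequencies $|k|\ge\epsilon$, and the other frequencies contribute $O(\epsilon^{1/2}\mu^\eta)$ on the ball.

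Return to \eqref{E} with $V=\D^aZ$. Up to $O(\mu^{3\eta})$, the right side is at most
\[
C\mu^\eta\sum_{j+|a'|=|a|}\big\||\D_\xi^jM_R|\,|\D^{a'}Z|\big\|.
\]
By \eqref{MR} and the last paragraph, the sum is $\om$ in mean. For $V=\Lambda Z$, the quantity $\eps^{-1}\D_0G$ consists of the terms $[\Lambda,\tau U_t]Z$ and $[\Lambda,B]\D_0Z$, and Lemma \ref{l.loc} applies. Gronwall's inequality and \eqref{equiv} give, at every time,
\begin{equation}\label{Zsmall}
[Z_\circ]+\|Z_\circ\|_{L^\infty}=\om.
\end{equation}

\smallskip
\emph{Step 3: The limiting amplitude equation.} We claim that
\begin{equation}\label{locsmall}
\sup_{|X|\le r}\big(|\tM|+|\nb\tB|\big)=\om\quad\text{for every fixed }r,\qquad e=o(1).
\end{equation}
Differentiate \eqref{lag} in $x$, and write $u_{tt}-c_\circ^2u_{xx}=(\D_t+c_\circ\D_x)(u_t-c_\circ u_x)$. By \eqref{Zsmall} and Lemma \ref{l.inf},
\begin{equation}\label{ell}
\int\cJ(\tM,W)=\int G_1\cdot W\quad\text{for all }W,\qquad\|G_1\|_\cX=\om.
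\end{equation}
Take any sequence with $\ell_0\to0$. Then $U_\circ\to(I,1)$. By Lemma \ref{l.inf} and \eqref{DY}, $\mu^{-\eta}\tM$ is precompact for locally uniform convergence. Every limit lies in $L^\infty_YL^2_\xi$, has finite $\cX$ norm, and solves \eqref{ell} with $G_1=0$. So it is a Rayleigh wave $\cR[w]$, with $\|w\|_{\mathbb H}\lesssim1$. By \eqref{DY}, $\mu^{-\eta}\tB$ and its gradient then converge to $\mathcal B[w]$ and its gradient.

Now test \eqref{lin} for $v=u_x$ with $W^\psi$. The term of size $\eps^{-1}$ is $\int\cJ(M,W^\psi)$, which vanishes. With $P=\tau(u_{xt}-c_\circ u_{xx})$, what remains is
\[
\frac d{ds}I_\psi(M)+\int(P+\beta X\cdot\nb P)\cdot\phi^\psi=\int\cT(B,M,W^\psi)+O(|d\bb_\circ/ds|).
\]
By \eqref{key}, \eqref{profile} and \eqref{MR}, the pair $(B_R,M_R)$ satisfies the same relation up to $\om$. Subtract the two. The term $\cT(\tB,\tM,W^\psi)$ contributes $O(\mu^{2\eta})$. In particular, the functions $\mu^{-\eta}I_\psi(\tM)$ are uniformly Lipschitz in $s$.

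Suppose that \eqref{locsmall} fails at times $s_j$ along a sequence. Translate time by $s_j$ and pass to a subsequence. The functionals $I_\psi$ determine $w$. Hence $\mu^{-\eta}\tM$ converges at each time to $\cR[w(s)]$, on a closed interval. By \eqref{key} and polarization,
\[
w_s=(\cL+\eta(\beta-1))w
\]
when tested against $\mathscr S_0$. By the density noted after \eqref{L2}, this holds in distributions. So $w$ is the semigroup solution, since $\cL$ is a smooth transport operator plus a bounded one. Conditions \eqref{A2} and \eqref{A3} give the endpoint conditions of Lemma \ref{l.dich}. Thus $w=0$, a contradiction. Taking $s_j=0$ gives $e=o(1)$, and \eqref{locsmall} is proved.

By interpolation, $\D_\xi^j\tM=\om$ in $L^2$ on fixed balls for $j<N$, and in $L^\infty$ on fixed balls for $j\le2$.

\smallskip
\emph{Step 4: A corrector.} Put $v_R=v[m_R]$, $n_R=m_R+\beta\xi m_R'$ and $G_R=\cT(B_R,M_R,\cdot)$. By \eqref{key} and Lemma \ref{l.fred}, there is a localized $V_1=(\nb v_1,\pi_1)$ with
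\[
\int\cJ(V_1,W)=\int P_RG_R\cdot W+2c_\circ\,\D_\xi v[P_RQ(m_R)]\cdot\phi.
\]
We approximate $\eps^{-1}u_x$, $\tau U_x$ and $\tau u_{xt}$ by
\[
v_a=v_R+\eps v_1,\qquad V_a=M_R+\eps V_1,\qquad\omega_a=-c_\circ\D_\xi v_a+\eps v[n_R].
\]
Since $v[n_R]=(1-\beta+\beta X\cdot\nb)v_R$, the chain rule gives
\begin{align*}
\D_0v_a&=\omega_a+\eps\D_sv_R+O(\eps^2R^C),\\
\D_0\omega_a&=c_\circ^2\D_\xi^2v_a-2\eps c_\circ\D_\xi v[n_R]-\eps\D_s(c_\circ\D_\xi v_R)+O(\eps^2R^C).
\end{align*}
Here $\D_s$ acts through $R$ and $U_\circ$, and the remainders are localized.

The difference between the solution and its approximation is $\tM+O(\eps R^C)$. It solves \eqref{lin} with
\begin{align*}
\eps^{-1}g&=-\D_sv_R+O(\eps R^C),\\
\eps^{-1}f&=2c_\circ\D_\xi v[n_R-P_RQ(m_R)]+\D_s(c_\circ\D_\xi v_R)+O(\eps R^C),\\
\eps^{-1}G&=\cT(\tB,M_R,\cdot)+(1-P_R)G_R+\eps\cT(B,V_1,\cdot).
\end{align*}
By \eqref{profile} and \eqref{MR}, $\|n_R-P_RQ(m_R)\|_{\mathbb H}\lesssim R^{1/2-\sigma}$. Also $|\D_\xi G_R|\lesssim\langle X\rangle^{-2\sigma}$ is bounded in $L^2$, so $\|(1-P_R)\D_\xi G_R\|_\cX\lesssim R^{-1/2}$. With \eqref{Zsmall}, we conclude that in $\cX$,
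\begin{equation}\label{src}
\eps^{-1}\nb g,\ \eps^{-1}f,\ G=\om,\qquad\eps^{-1}\D_0G=-c_\circ\D_\xi\cT(\tB,M_R,\cdot)+\om.
\end{equation}

Apply $\Lambda$ or $\D_\xi^N$ to this system. The commutator adds a term to $G$ that is $\om$ in $L^2$. To bound the pressure $\pi$, apply the same operator to \eqref{ell} and test with a field satisfying $\cof F_\circ:\nb\phi=\pi$. Together with Lemma \ref{l.energy}, this gives \eqref{equiv} for $\Lambda\tM$ and for $\D_\xi^N\tM$.

\smallskip
\emph{Step 5: The lowest order energy of $\tM$.} Consider \eqref{E} with $j=\frac12$. By \eqref{src}, \eqref{locsmall} and Lemma \ref{l.loc}, the right side is at most
\[
o(\mu^{2\eta})+C\mu^\eta\|\Lambda(\tB\otimes\D_\xi M_R)\|.
\]
Split the last product into dyadic pieces $|X|\sim2^i$, and use $\|\Lambda h\|^2\le\|h\|(\|\D_\xi h\|+\ell\|h\|)$. The $i$-th piece is $O(2^{i(1/2-\sigma)}\mu^\eta)$, which is summable. Each fixed piece is $\om$ by \eqref{locsmall}. Since $e=o(1)$, Gronwall's inequality gives $\|\Lambda\tM\|=\om$.

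\smallskip
\emph{Step 6: The highest order energy of $\tM$.} Let $(V,\omega)=\D_\xi^N\tM$, with $V=(\nb v,\pi)$. Terms of \eqref{E} that contain fewer than $N$ derivatives of $\tM$ in one factor are $o(\mu^{2\eta})$, by \eqref{MR} and Step 3. In the leading commutator term, \eqref{Zsmall} lets us replace $\D_0$ by $-c_\circ\D_\xi$. The other terms of top order have no factor $N$. Hence
\begin{equation}\label{top}
\frac{dE}{ds}\le-(2N-C_0)E+Nc_\circ\int\cT(M_R,V,V)+o(\mu^{2\eta}).
\end{equation}
We need the sharp size of this integral. Apply $\D_\xi^N$ to \eqref{ell} and test with $V$. Since $\omega=-c_\circ\D_\xi v+\om$, we obtain
\[
E=c_\circ^2\|\D_\xi v\|^2+o(\mu^{2\eta}).
\]

Fix a large number $K$, and split $V$ smoothly at frequency $|k|\sim K$. By \eqref{locsmall}, the low part is $\om$ on fixed balls, so it contributes $o(\mu^{2\eta})$. Cut the high part off at $|X|\sim1/(10\ell)$. By \eqref{ell} and Lemma \ref{l.fred}, it is then within $\om$ of a Rayleigh wave with spectrum in $|k|\ge K$.

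We evaluate the integral by \eqref{cubic}, with $k_1$ the frequency of $m_R$. The ratio $\vartheta|k_2k_3|^{1/2}/k_{\max}$ is bounded. For bounded $k_1$ it tends to $1$ as $K\to\infty$. Since $\|\hat m_R\|_{L^1}\le\frac45$, Young's inequality and \eqref{quad} give, for $K$ large,
\[
c_\circ\Big|\int\cT(M_R,V,V)\Big|\le\tfrac95c_\circ^2\|\D_\xi v\|^2+o(\mu^{2\eta})=\tfrac95E+o(\mu^{2\eta}).
\]
So \eqref{top} becomes $dE/ds\le-(N/5-C_0)E+o(\mu^{2\eta})$. For $N$ large this gives $\|\D_\xi^N\tM\|=\om$. Together with \eqref{Zsmall}, Step 5 and Lemma \ref{l.inf}, the theorem follows.
\end{proof}

\section{Justification of A Priori Assumptions}\label{sec.just}

We first produce data that satisfy all compatibility conditions. We do so by driving the plate from rest during $-1\le t\le0$.

\begin{lemma}\label{l.data}
Let $k$ be given, $L$ large and $\ell_0$ small. There are smooth solutions of \eqref{lag} near $t=0$, depending continuously on $e$ in the unit ball of $\mathbb E$, that satisfy \eqref{A2} and $\|u(0)\|_{C^k}+\|u_t(0)\|_{C^k}\le\ell_0$.
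\end{lemma}

\begin{proof}
Let $a$ be the Schwartz primitive of $m_R|_{s=0}+\ell_0^\eta e$. Use the Rayleigh waves of the rest state, with speed $\bar c$, to define
\[
u^1=T^{-1}\ell_0^2\,v[a]\big((x-\bar ct)/\ell_0,\,y/\ell_0\big).
\]
Let $p^1$ be its pressure. For each $j$, both are $O(T^{-1}\ell_0^{-C_j})$ in $C^j$. Let $\chi(t)$ vanish near $t=-1$ and equal $1$ for $t\ge-\frac12$. Add the force $2\chi'u^1_t+\chi''u^1$ to \eqref{lag}; it vanishes for $t\ge-\frac12$.

The pair $(\chi u^1,1+\chi p^1)$ solves the forced problem up to $O(T^{-2}\ell_0^{-C_j})$ in $C^j$. By Proposition \ref{p.lwp}(a), for fixed $j$ and large $L$ there is an exact solution on $[-1,1]$ within $O(T^{-2}\ell_0^{-C_j'})$ of it in $C^j$. The exponents $C_j,C_j'$ do not depend on $L$. Since $T=\ell_0^{-L}$, the claims follow for $L$ large.
\end{proof}

\begin{lemma}\label{l.deg}
For some $e\in\mathbb E$, this solution exists on $[0,T)$ and satisfies \eqref{A1} for all $s\ge0$.
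\end{lemma}

\begin{proof}
Let $\mathcal O$ be the set of $(e,S)$, with $\|e\|_{\mathbb H}<1$ and $S\ge0$, for which the solution exists on $0\le s\le S$ and satisfies \eqref{A1} there with strict inequalities. By Proposition \ref{p.lwp}, $\mathcal O$ is open in $\mathbb E\times[0,\infty)$. At a point of its closure, the solution still exists up to $s=S$ and satisfies \eqref{A1}. So the map
\[
\Phi(e,S)=\big(\mu^{-\eta}I_{\psi_i}(\tM)\big|_{s=S}\big)_{i=1}^d
\]
is continuous on the closure. By Theorem \ref{t.en}, for $\ell_0$ small every zero of $\Phi$ in the closure belongs to $\mathcal O$.

The Brouwer degree of $\Phi(\cdot,S)$ on the slice of $\mathcal O$ at $S$ is therefore independent of $S$. At $S=0$ the slice contains a fixed ball about the origin, and $\Phi(e,0)=\Pi e+o(1)$. So the degree is $\pm1$, and no slice is empty. If $d=0$, this is the usual continuity argument. The closures of the slices are compact and nested, and any $e$ in their intersection will do.
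\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take the solution of Lemma \ref{l.deg}, with $\ell_0$ small. Lemma \ref{l.data} gives (i), and \eqref{A1} gives (ii). By Lemma \ref{l.inf} and \eqref{MR}, uniformly on the plate,
\[
\tau\bb_x=\cR[m_*](X)+O(\mu^\eta),\qquad\tau\bb_t=-c_\circ\cR[m_*](X)+O(\mu^\eta).
\]
With \eqref{normal}, this gives the upper bounds in (iii), and the lower bounds for $\D v$ and $\D F$. Since $U-U_\circ=O(\eps|X|)$, the normalization of $\cR$ gives (iv).

Finally, $\zeta(0)\ne0$ in \eqref{mode}. So on $Y=0$ the normal component of $\D_\xi v[m_*]$ is a nonzero multiple of the Hilbert transform of $m_*$. Up to a factor close to one and a small error, this component is $\tau$ times the curvature of the face $y=0$. The lower bound for $\theta$ follows.
\end{proof}

\appendix
\section{Local Existence and Continuation}

Fix a small $\delta_0>0$. A smooth pair $(u,p)$ on $[-1,T_1]\times\overline\Omega$ is \emph{admissible} if $|F-I|+|p-1|<\delta_0$ and $(u,p-1)$ vanishes to infinite order at $t=-1$. Let
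\[
\mathcal P(u,p)=\big(u_{tt}-\dv(F-p\cof F),\ \det F-1,\ (F-p\cof F)e_2|_{\D\Omega}\big).
\]

\begin{proposition}\label{p.lwp}
\begin{enumerate}
\item[(a)] The map $\mathcal P$ is injective on admissible pairs. Near each of them it has a smooth tame inverse, defined on an open set of smooth data that are flat at $t=-1$.
\item[(b)] An admissible pair that solves \eqref{lag} near $T_1$ extends as a solution beyond $T_1$.
\item[(c)] Suppose that a smooth solution on $[0,T_1)$ has $\|\bb-\bar\bb\|_{W^{1,q}}$ small, and that its tangential derivatives $\D^a\bb$, $|a|\le11$, are bounded in $L^2$. Then it is smooth up to $T_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We use the Nash--Moser theorem \cite[Theorem III.1.1.1]{Ha}. It states that a smooth tame map of tame Fr\'echet spaces is locally invertible, with smooth tame inverse, if its derivative has a smooth tame family of inverses on an open set.

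The linearized problem is \eqref{lin} with $g=0$, the boundary data being included in $G$. By the Piola identity, $z=(\cof F)^\top v$ satisfies $\dv z=\cof F:\nb v$. After subtracting a solution of the divergence equation, we may assume $\dv z=0$. Change the test function in the same way. We obtain a second order evolution equation in the fixed space of divergence-free $H^1$ fields. Its mass form is positive. Its principal stiffness form is symmetric, and it is coercive modulo $L^2$ by the proof of Lemma \ref{l.energy}. Galerkin's method gives a unique solution.

Differentiation in $t$ and $x$ preserves this space and the flatness of the data. In the resulting energy estimates, the commutators are integrated by parts in $t$, as in Lemma \ref{l.energy}. The pressure is recovered from the surjectivity of $\dv:H^1\to L^2$. Normal derivatives are recovered algebraically, as in \eqref{normal}. Induction and the interpolation inequalities for $C^j$ norms give, with a fixed $j_0$,
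\[
\|(v,\pi)\|_{C^j}\le C_j\big(\|(f,G)\|_{C^{j+j_0}}+\|U\|_{C^{j+j_0}}\|(f,G)\|_{C^{j_0}}\big)
\]
when $U$ is bounded in $C^{j_0}$. So the theorem applies. Since $\mathcal P$ is quadratic, the difference of two solutions solves the problem linearized at their midpoint. This gives injectivity, and in the same way uniqueness for the initial value problem.

(b) Extend the pair smoothly beyond $T_1$. Its residual vanishes to infinite order at $T_1$. An arbitrarily small change in $C^\infty$, supported in $t\ge T_1$, makes the residual vanish near $T_1$. Now apply (a).

(c) Suppose the tangential derivatives of $\bb$ of order at most $j$ are bounded in $L^2$, with $j\ge11$. As in Lemma \ref{l.inf}, those of order at most $j-3$ are bounded in $L^\infty$. For $|a|=j+1$, the source $G^a$ is then bounded in $L^2$, and $\D_tG^a$ is linear in the derivatives of order $j+1$. Lemmas \ref{l.energy} and \ref{l.press} give a linear Gronwall inequality for these derivatives. By induction all tangential derivatives are bounded, and \eqref{normal} bounds the rest.
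\end{proof}

\end{document}
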